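# The Dirichlet p-Laplacian can have uncountably many eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\ge3$, $1<p\le N$ and $p\neq2$. We show that every bounded domain in $\mathbb R^N$ has a subdomain of almost full measure on which the Dirichlet $p$-Laplacian has a perfect set of eigenvalues beginning at the second eigenvalue. Thus, for every $p\ne2$, the spectrum on a bounded domain need be neither discrete nor countable.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$ be a bounded domain, that is, a bounded connected open set. Write $\Phi(\xi)=|\xi|^{p-2}\xi$. Let $\operatorname{Spec}_p(\Omega)$ be the set of $\lambda$ for which
$$-\Delta_pw=\lambda\Phi(w),\qquad w\in W^{1,p}_0(\Omega),$$
has a nonzero solution.

Szulkin and Willem [24] solve the forced problem $-\Delta_pu-V\Phi(u)=f$ when its energy is weakly coercive. For constant $V=\lambda$, with no coercivity assumption, the nonlinear Fredholm alternative [16] gives solvability and a priori bounds whenever $\lambda\notin\operatorname{Spec}_p(\Omega)$. The basic question is how large this exceptional set can be. It goes back to Fučík, Nečas, Souček and Souček [16], who proved countability for related functionals under stronger hypotheses. Lindqvist [19] asked whether the eigenvalues can be enumerated and whether the spectrum is discrete. Bobkov [7] records in 2026 that neither property is known.

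**Previous results.**

- The spectrum is closed, and the first eigenvalue $\lambda_1$ is simple and isolated [2, 18, 19]. There is a second eigenvalue $\lambda_2$ [12], and an unbounded sequence of Ljusternik–Schnirelmann (LS) eigenvalues.
- Binding and Rynne [5] produced any prescribed finite number of non-LS eigenvalues for periodic and Neumann problems with a weight or a potential.
- Brasco and Franzina [8] found a non-discrete spectrum for a different problem, with an $L^q$ constraint, $q<p$, on disconnected sets.
- For the problem above, Bobkov [7] found a non-LS eigenvalue on certain planar rectangles, for $p>2$ close to $2$.
- On finite graphs the spectrum is always finite (Colbrook [10]).

We answer the discreteness and countability questions in the negative.

**Theorem.** *Let $N\ge3$, $1<p\le N$ and $p\ne2$. For every bounded domain $\Omega_0\subset\mathbb R^N$ and every $\epsilon>0$ there is a domain $\Omega\subset\Omega_0$ with*
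$$|\Omega_0\setminus\Omega|<\epsilon,\qquad \lambda_2(\Omega)<\lambda_2(\Omega_0)+\epsilon,$$
*such that $\operatorname{Spec}_p(\Omega)$ contains a perfect set whose least element is $\lambda_2(\Omega)$. In particular, every neighbourhood of $\lambda_2(\Omega)$ contains continuum many eigenvalues.*

So isolation fails already at the second eigenvalue, and no countable family of minimax procedures can produce the whole spectrum.

**Corollary.** *For the same $p$ and $N$, every $n$ and every $\epsilon>0$, there is a smooth bounded domain with at least $n$ non-LS eigenvalues in $(\lambda_2,\lambda_2+\epsilon)$.*

The proof does not cover $N=2$ or $p>N$. It also does not decide whether the spectrum of a smooth domain is discrete.

**Method.** Local minima of the larger of the Rayleigh quotients of $u^+$ and $u^-$ are eigenvalues, and they are stable under perturbation (Section 2). For $p\ne2$, comparison between sign-changing sub- and supersolutions fails in suitable arbitrarily small "rooms" (Section 3). This is a small-scale, unforced form of the non-uniqueness found in [14, 15] and recalled in [24]. We attach such a room to the domain and let the eigenfunction itself supply its boundary values. In the spirit of Amann's three-solutions theorem [1], this creates a second local minimum just above a given one (Section 4). We then iterate (Section 5).

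**Standard facts.** We use the following.

- **(R1)** The weak comparison principle for $-\Delta_p$.
- **(R2)** Bounded solutions of $-\Delta_pw=F\in L^\infty$ satisfy Hölder estimates for $\nabla w$, in the interior and up to $C^{1,\alpha}$ boundary portions on which they vanish [17, 22]. On a smooth bounded domain, with fixed continuous boundary values and uniformly bounded $F$, the solutions are equicontinuous up to the boundary [20].
- **(R3)** The strong maximum principle and Hopf's lemma for nonnegative solutions of $-\Delta_pw=c(x)w^{p-1}$ with $c\in L^\infty$ [23].
- **(R4)** If $v\ge0$ and $-\Delta_pv\le\Lambda v^{p-1}$ in $B_{2r}$, $r\le1$, then $\sup_{B_r}v\le C(N,p,\Lambda)\,r^{-N/p}\|v\|_{L^p(B_{2r})}$ [20].

From now on $p$ and $N$ are as in the Theorem.

## 2. Wells

Functions are extended by zero. An *energy* is a pair $E=(\Omega,\mu)$, where $\Omega\subset\Omega_0$ is open and $\mu=V\,dx+\kappa\,d\sigma$. Here $\sigma$ is the surface measure of a compact smooth hypersurface, and $V,\kappa\ge0$ are bounded and vanish outside $\Omega$. We set
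$$E(v)=\int|\nabla v|^p\,dx+\int|v|^p\,d\mu\qquad(v\in W_0^{1,p}(\Omega)),$$
and $E=+\infty$ on the rest of $L^p(\Omega_0)$. We identify $\Omega$ with $(\Omega,0)$. The notation $E_j\to E$ means $\Gamma$-convergence in $L^p$. Energies are equicoercive, so this convergence is metrizable [13, Chapter 10].

An eigenfunction of $E$ with eigenvalue $\lambda$ is a nonzero critical point $w$ of $E-\lambda\|\cdot\|_p^p$. Testing with $\varphi\min(kw^\pm,1)$, where $0\le\varphi\in C_c^\infty(\mathbb R^N)$, and letting $k\to\infty$ gives
$$-\Delta_pw^\pm\le\lambda(w^\pm)^{p-1}\quad\text{in }\mathbb R^N.\tag{2.1}$$
By (R4), normalized eigenfunctions with bounded eigenvalues are uniformly bounded.

Put
$$\Sigma=\{u\in L^p(\Omega_0):\|u^+\|_p=\|u^-\|_p=1\},\qquad J_E(u)=\max\{E(u^+),E(u^-)\}.$$
For sign-changing $v$, write $\hat v=v^+/\|v^+\|_p-v^-/\|v^-\|_p$. A *well* for $E$ is a relatively open set $U\subset\Sigma$ such that
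$$m(E,U):=\inf_{\overline U}J_E<\inf_{\partial U}J_E,$$
with $\inf\emptyset=\infty$. The set $M(E,U)$ of minimizers is then a nonempty compact subset of $U$. Any small neighbourhood of a nonempty, relatively open and closed part of $M(E,U)$ is again a well.

**Lemma 1.** *Let $E_j\to E$.*

(a) *A well $U$ for $E$ is a well for $E_j$ when $j$ is large, and $m(E_j,U)\to m(E,U)$. If $u_j\in\overline U$ and $J_{E_j}(u_j)\to m(E,U)$, then a subsequence converges to a point of $M(E,U)$.*

(b) *An $L^p$ limit of normalized eigenfunctions $w_j$ of $E_j$, with eigenvalues tending to $\lambda$, is an eigenfunction of $E$ with eigenvalue $\lambda$.*

*Proof.* (a) We have $E_j(v)=E_j(v^+)+E_j(v^-)$. If $v_j$ is a recovery sequence for $u\in\Sigma$ with $E(u)<\infty$, the liminf inequality therefore forces $E_j(v_j^\pm)\to E(u^\pm)$. Hence $J_{E_j}$ $\Gamma$-converges to $J_E$ on $\Sigma$, and (a) follows from equicoercivity.

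(b) If $w_j$ has eigenvalue $\lambda^{(j)}$, it minimizes the convex functional $E_j(v)-p\lambda^{(j)}\int\Phi(w_j)v$. This property passes to the limit. ∎

For global minimizers, the first part of the next lemma is the familiar description of $\lambda_2$; compare [11, 12]. We need it for local minimizers.

**Lemma 2.** *Let $U$ be a well, $m=m(E,U)$ and $u\in M(E,U)$. Suppose $u$ takes both signs in a connected open subset of $\Omega$ on which $\mu$ has no surface part. Put*
$$w_\theta=\theta^{1/p}u^+-(1-\theta)^{1/p}u^-,\qquad0\le\theta\le1.$$
*Exactly one of these functions, $w$, is an eigenfunction with eigenvalue $m$, and it has $0<\theta<1$. Moreover, if $\xi\in L^\infty$ and $E_\tau=E+\tau\int\xi|\cdot|^p$, then*
$$m(E_\tau,U)\le m+\tau\int\xi|w|^p+o(\tau)\qquad(\tau\downarrow0).\tag{2.2}$$

*Proof.* Let $Q=E-m\|\cdot\|_p^p$, a $C^1$ functional on $W_0^{1,p}(\Omega)$. Then $Q(u^\pm)\le0$. The functionals $T_\pm=Q'(u^\pm)$ are nonzero by (R3), and
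$$T_\theta:=Q'(w_\theta)=\theta^{(p-1)/p}T_+-(1-\theta)^{(p-1)/p}T_-.$$
So $T_\theta$ vanishes for at most one $\theta$, and not at the endpoints.

*An estimate.* For $0\le v\in W^{1,p}_0(\Omega)$ let $e_v(s)=\int_{\{0<v<s\}}|\nabla v|^p$. Call $v$ *tame* if $e_v(s)=O(s)$ as $s\downarrow0$. Suppose $v$ is tame, $vu^+=0$, $\varphi\in C_c^\infty(\Omega)$ and $\beta>0$. We claim that, as $\tau\downarrow0$,
$$Q\big((u^+-\beta v+\tau\varphi)^+\big)\le\tau\big(\langle T_+,\varphi\rangle+C_v\beta^{p-1}\|\varphi\|_\infty\big)+o(\tau).\tag{2.3}$$
Let $y_0=u^++\tau\varphi$ and $y=(y_0-\beta v)^+$. Then $y\le|y_0|$, with equality except on a set where $|y_0|\le\tau|\varphi|$. On $\{v=0\}$ we have $|\nabla y|\le|\nabla y_0|$. On $\{v>0\}$ we have $y=(\tau\varphi-\beta v)^+$. Hence
$$Q(y)\le Q(y_0)+2^p\beta^pe_v(\tau\|\varphi\|_\infty/\beta)+O(\tau^p),$$
which gives (2.3). The same estimate holds with the roles of $u^+$ and $u^-$ exchanged.

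*Both $u^\pm$ are tame.* Suppose $u^-$ is not, and let $v_s=(u^--s)^+$. Since $Q(v_s)\le-e_{u^-}(s)+Cs$, the open set $\{s>0:Q(v_s)<0\}$ accumulates at $0$. Choose a small $s$ in it at which the monotone function $e_{u^-}$ is differentiable. Then $v_s$ is tame. Choose $\varphi$ with $\langle T_+,\varphi\rangle<0$, then $\beta$ small, then $\tau$ small. The function $y=u^+-\beta v_s+\tau\varphi$ has $Q(y^+)<0$ by (2.3), while $Q(y^-)<0$ and $\hat y\in U$ by continuity. This contradicts minimality. The case of $u^+$ is symmetric.

*A deformation.* Let $\xi\in L^\infty$ satisfy $\int\xi|w_\theta|^p<0$ whenever $T_\theta=0$. Put $Q_\tau=Q+\tau\int\xi|\cdot|^p$. We show:
$$\text{for small }\tau>0\text{ there is }y\text{ with }\hat y\in U\text{ and }Q_\tau(y^\pm)<0.\tag{2.4}$$
A partition of unity in $\theta$ gives a continuous map $\theta\mapsto\varphi_\theta$, into a finite-dimensional subspace of $C_c^\infty(\Omega)$, such that
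$$\int\xi|w_\theta|^p+\langle T_\theta,\varphi_\theta\rangle<0\qquad(0\le\theta\le1).$$
Let $y_\theta=w_\theta+\tau\varphi_\theta$. For small $\tau$ we have $Q_\tau(y_\theta^+)+Q_\tau(y_\theta^-)=Q_\tau(y_\theta)<0$ for all $\theta$.

Fix $\theta_0>0$ close to $0$ and $\theta_1<1$ close to $1$. By (2.3) and homogeneity, $Q_\tau(y_{\theta_1}^+)<0$ and $Q_\tau(y^-_{\theta_0})<0$ for small $\tau$. The two relatively open sets $\{\theta\in[\theta_0,\theta_1]:Q_\tau(y_\theta^\pm)<0\}$ are thus nonempty and cover the interval, so they meet. Since $\hat y_\theta\to u$ uniformly on this interval, (2.4) follows.

If no $T_\theta$ vanished, (2.4) with $\xi=0$ would contradict minimality. This gives $w$. For general $\xi$, apply (2.4) to $\xi-c$ with any $c>\int\xi|w|^p$. This gives (2.2). ∎

When Lemma 2 applies to all of $M(E,U)$, we write $\mathcal W(E,U)$ for the set of resulting eigenfunctions. By Lemma 1(b) and the uniqueness of $\theta$, these eigenfunctions converge whenever the energies, the minimizers and their levels converge.

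On a domain $\Omega$, the level of every well lies in $\operatorname{Spec}_p(\Omega)$. Also $m(\Omega,\Sigma)=\lambda_2(\Omega)$, because an eigenfunction changes sign exactly when its eigenvalue exceeds $\lambda_1$.

**Lemma 3.** *Let $\Omega$ be a domain and $G\subset\Omega$ open. Suppose $U$ is a well for $E_V=(\Omega,V1_G\,dx)$ for all positive $V\in C(\overline G)$. For a dense set of such $V$, all members of $\mathcal W(E_V,U)$ have the same modulus on $G$.*

*Proof.* The function $V\mapsto m(E_V,U)$ is Lipschitz. A real Lipschitz function on an open subset of a separable Banach space is Gâteaux differentiable on a dense set [4, Chapter 6]. At such a point, (2.2) applied to $\pm\xi$ shows that the derivative is $\xi\mapsto\int_G\xi|w|^p$ for every $w\in\mathcal W(E_V,U)$. ∎

Measures can be replaced by holes. This is the "strange term" of Cioranescu and Murat [9]; see [3] for a nonlinear version. We include the proof.

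**Lemma 4.** *Let $\mu$ be concentrated on an open set $G\subset\Omega$. There are finite unions $H_j\subset G$ of disjoint closed balls such that $|H_j|\to0$ and $\Omega\setminus H_j\to(\Omega,\mu)$.*

*Proof.* Spread the surface part of $\mu$ over a thin normal layer and restrict it to $G$. By compactness of the trace, these energies converge to $(\Omega,\mu)$. So we may assume $\mu=V\,dx$.

Consider the closed cubes $I\subset G$ of a grid of mesh $\delta$. From each remove a concentric closed ball of radius $r_I$, where
$$\operatorname{cap}_p(B_{r_I},B_{\delta/2})=\int_IV.$$
Remove nothing if the integral is zero. These radii exist because $p\le N$, and $\max_Ir_I/\delta\to0$ by scaling. For fixed $\theta\in(0,\frac12)$, let $A$ be the union of the concentric balls of radius $\theta\delta$. Then $|A|\le C\theta^N$.

*Upper bound.* Let $\zeta_\delta$ be $0$ on the holes, $1$ outside the surrounding balls $B_{\delta/2}$, and radial $p$-harmonic in between. Then $\int_I|\nabla\zeta_\delta|^p=\int_IV$. The explicit radial formula shows that the fraction of this energy lying outside $A$ tends to $0$. Hence $\zeta_\delta\to1$ and $\nabla\zeta_\delta\to0$ in measure, while $|\nabla\zeta_\delta|^p\,dx\rightharpoonup V\,dx$. For $v\in C_c^\infty(\Omega)$ it follows that
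$$\int|\nabla(\zeta_\delta v)|^p\to\int|\nabla v|^p+\int V|v|^p.$$
Density gives the upper bound in general.

*Lower bound.* Let $v_\delta\rightharpoonup v$ in $W_0^{1,p}(\Omega)$, with $v_\delta=0$ on the holes. Integrate $|\nabla v_\delta|^p\ge|\nabla v|^p+p\Phi(\nabla v)\cdot\nabla(v_\delta-v)$ over $A^c$. This gives
$$\liminf_{\delta\to0}\int_{A^c}|\nabla v_\delta|^p\ge\int|\nabla v|^p-o(1)\qquad(\theta\to0).$$
Let $c_I$ be the mean of $v_\delta$ on the sphere $\partial B_{\theta\delta}$ in $I$. Spherical averaging and monotonicity of capacity give $\int_A|\nabla v_\delta|^p\ge\sum_I|c_I|^p\int_IV$. The sum tends to $\int V|v|^p$, since $\sum_I\int_I|v_\delta-c_I|^p\le C_\theta\delta^p$ by Poincaré's inequality. Now let $\theta\to0$. ∎

## 3. Comparison fails in arbitrarily small rooms

**Lemma 5.** *Let $\beta>0$ and let $B$ be a ball. There are a smooth domain $R\Subset B$ with connected exterior, a measurable $q$ with $0\le q\le\beta$, and $z_1,z_2\in W^{1,p}(R)\cap C(\overline R)$ such that*
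$$-\Delta_pz_1\le q\Phi(z_1),\qquad-\Delta_pz_2\ge q\Phi(z_2)\quad\text{in }R,$$
$$z_1<z_2\ \text{ on }\partial R,\qquad z_1>z_2\ \text{ somewhere in }R,$$
*and $z_1+z_2$ takes both signs on $\partial R$.*

*Proof.* By scaling, it suffices to find $R\subset B_1$ for arbitrarily small $\beta$.

**Case $p<2$.** Krol' constructed planar $p$-harmonic functions $P=r^d\omega(\phi)$, with $\omega$ smooth and sign-changing, of arbitrarily large degree $d$; see [6, Theorem 4.1]. Critical points of nonconstant planar $p$-harmonic functions are isolated [21], so $|\nabla P|\ge cr^{d-1}$. Choose $(d-1)(2-p)>2$, and regard $P$ as a function on $R=B_1\subset\mathbb R^N$.

For $\beta<\lambda_1(B_1)$ put
$$I(z)=\int_R|\nabla z|^p-\beta\int_{R\cap\{P<0\}}(z^+)^p.$$
Take $v\in C_c^\infty(B_1)$ with $v=1$ on $B_{1/2}$. Since $P$ is $p$-harmonic, for small $t>0$,
$$\int_R\big(|\nabla(P+tv)|^p-|\nabla P|^p\big)\le C\int_R\min\{t^p,t^2|\nabla P|^{p-2}\}\le Ct^{p+2/(d-1)}.$$
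The set $B_{1/2}\cap\{-t/2<P<0\}$ has measure at least $ct^{2/d}$. Therefore
$$I(P+tv)-\int_R|\nabla P|^p\le Ct^{p+2/(d-1)}-c\beta t^{p+2/d}<0$$
for small $t$. For small $\delta>0$ we still have $I(P+tv-\delta)<\int_R|\nabla P|^p$.

Let $z_1$ minimize $I$ on $P-\delta+W_0^{1,p}(R)$. It is bounded and continuous on $\overline R$ [20]. Since $\int_R|\nabla z_1|^p\ge\int_R|\nabla P|^p$, the set $\{P<0<z_1\}$ is nonempty. Take $q=\beta1_{\{P<0<z_1\}}$ and $z_2=P$. Then $-\Delta_pz_1=q\Phi(z_1)$ and $-\Delta_pz_2=0\ge q\Phi(z_2)$. The boundary assertions hold for small $\delta$.

**Case $2<p\le N$.** Let $\chi(r)$ be smooth and nonincreasing, equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$. For $k,\eta\in(0,1)$ define a radial function $z$ by
$$r^{N-1}(z')^{p-1}=k(\chi+\eta),\qquad z'>0,\qquad z(\tfrac14)=1.$$
Then $-\Delta_pz=q\Phi(z)$ for $r>0$, where $q=-k\chi'r^{1-N}z^{1-p}$ on $[\frac14,\frac12]$ and $q=0$ elsewhere. Fix $k$ so that $0\le q\le\beta$ for all $\eta$. Since $p\le N$, we have $z\to-\infty$ as $r\to0$.

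The linearized operator is $\mathcal L=-\operatorname{div}(A\nabla)-c$, with $A=D\Phi(\nabla z)$ and $c=(p-1)q|z|^{p-2}$. It is smooth and elliptic away from the origin, and $\int c\,dx$ has a positive lower bound independent of $\eta$. Define
$$v=\begin{cases}(1+z/L)^+&\text{where }z<0,\\1&\text{where }z\ge0\text{ and }r\le\frac12,\\(3-4r)^+&\text{where }r\ge\frac12.\end{cases}$$
Then
$$\int(A\nabla v\cdot\nabla v-cv^2)\le\frac CL+C\eta^{(p-2)/(p-1)}-\int c\,dx<0$$
for large $L$ and small $\eta$.

A segment has zero $2$-capacity when $N\ge3$. So the quadratic form remains negative for some $v\in C_c^\infty(B_1\setminus[0,e_1])$. Form $R\supset\operatorname{supp}v$ by removing a thin neighbourhood of this segment from a slightly smaller ball and rounding the edge. The exterior of $R$ is connected, and $z$ takes both signs on $\partial R$.

The first Dirichlet eigenvalue of $\mathcal L$ on $R$ is negative, say $-a$. Let $\varphi>0$ be its eigenfunction, and put $\psi=\varphi+\tau\varphi^2-\tau^2$. Then
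$$\mathcal L\psi=-a\varphi+\tau\big((c-2a)\varphi^2-2A\nabla\varphi\cdot\nabla\varphi\big)+c\tau^2.$$
By Hopf's lemma, $\varphi+|\nabla\varphi|^2>0$ on $\overline R$. So for small $\tau>0$ we have $\mathcal L\psi<0$ on $\overline R$, $\psi<0$ on $\partial R$, and $\psi>0$ somewhere. Take $z_2=z$ and $z_1=z+t\psi$ with $t>0$ small. ∎

## 4. Splitting a well

Fix coordinates $x=(x',x_N)$, a $C^{1,\alpha}$ function $f(x')$ and a number $h>0$. For an open ball $D\subset\mathbb R^{N-1}$ let
$$C(D)=\{x:x'\in D,\ |x_N-f(x')|\le h\},$$
always assumed to lie in $\Omega_0$. Its top and bottom *faces* are given by $x_N=f(x')\pm h$. Let $\Omega$ be a domain.

- $D$ is *free* for $\Omega$ if $\Omega$ coincides with $\{|x_N-f(x')|>h\}$ in a neighbourhood of $C(D)$.
- A *$D$-modification* of $\Omega$ is an energy $(\Omega',\mu)$ with $\Omega\subset\Omega'\subset\Omega\cup C(D)$ and $\mu(\Omega)=0$.
- A well $U$ for $\Omega$ is *oriented over $D$* if $\partial_Nw>0$ on both faces for every $w\in\mathcal W(\Omega,U)$. Thus $w$ is positive just above $C(D)$ and negative just below it.

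**Lemma 6.** *Let $D$ be free for $\Omega$. Let the balls $D_j$ shrink to $x_0'\in D$, and let $E_j$ be any $D_j$-modification. Then $E_j\to\Omega$.*

*Let $U$ be a well for $\Omega$, and let $u_j\in\overline U$ be minimizers in wells of $E_j$, with levels tending to $m(\Omega,U)$. Then Lemma 2 applies to $u_j$ for large $j$. A subsequence of the eigenfunctions converges to a member of $\mathcal W(\Omega,U)$. The convergence is locally $C^1$ in $\Omega$, and up to the faces over $D\setminus\{x_0'\}$.*

*Proof.* On $W_0^{1,p}(\Omega)$ the energies coincide. It remains to show that a weak limit $v$ of functions $v_j\in W_0^{1,p}(\Omega\cup C(D_j))$ lies in $W_0^{1,p}(\Omega)$. Take a cutoff $\zeta$ that equals $1$ near the limiting segment and is supported close to it. Then $(1-\zeta)v_j\in W_0^{1,p}(\Omega)$ for large $j$. Also $\zeta v\in W_0^{1,p}(\Omega)$, since $v=0$ a.e. outside $\Omega$ and $\partial\Omega$ is $C^1$ near $\operatorname{supp}\zeta$.

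By Lemma 1, all limit points of $u_j$ lie in $M(\Omega,U)$, so $u_j$ takes both signs in $\Omega$ for large $j$. The rest follows from Lemmas 1 and 2 and (R2). ∎

**Proposition 7.** *Let $D$ be free for the domain $\Omega$, and let $U$ be a well oriented over $D$. Let $D'\subset D$ be a ball and let $\vartheta>0$. There is a domain $\Omega'$, with $\Omega\subset\Omega'\subset\Omega\cup C(D')$, that has wells $U$ and $U'\subset U$ satisfying*
$$0<m(\Omega',U')-m(\Omega',U)<\vartheta.$$

*Proof.*

**Step 1. Shrinking $D'$.** Put $\Lambda=m(\Omega,U)$. Let $x_\pm$ be the points of the top and bottom faces over the centre of $D'$. Fix a small $\rho$ such that $\partial_Nw>0$ on $\overline\Omega\cap\overline B_{2\rho}(x_\pm)$ for all $w\in\mathcal W(\Omega,U)$.

By Lemmas 1 and 6, we may shrink $D'$ about its centre so that *every* $D'$-modification $E$ has the following properties: $U$ is a well, Lemma 2 applies to its minimizers, and
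$$\pm w>0\quad\text{in }\Omega\cap\big(B_\rho(x_\pm)\setminus B_{\rho/2}(x_\pm)\big),\qquad w\in\mathcal W(E,U).\tag{4.1}$$
By monotonicity, $\lambda_1(\Omega_0)\le m(E,U)\le\Lambda$.

We also require that the faces of $C(D')$ lie in $B_{\rho/2}(x_\pm)$. Finally, $\rho$ and $D'$ are taken so small that $B_\rho(x_+)\cup C(D')\cup B_\rho(x_-)$ has first eigenvalue larger than $\Lambda$. This is possible by the Faber–Krahn inequality.

**Step 2. The room and its feeders.** Apply Lemma 5 with $\beta=\lambda_1(\Omega_0)$ in a small ball $B\Subset\operatorname{int}C(D')$, of radius $r_B$. Suppose $v\ge0$ is bounded and $-\Delta_pv\le\Lambda v^{p-1}$ in $R$. Comparison with the torsion function of $B$ gives $\sup_Rv\le\sup_{\partial R}v+C(\Lambda r_B^p)^{1/(p-1)}\sup_Rv$. We choose $r_B$ so small that
$$\sup_Rv\le2\sup_{\partial R}v.\tag{4.2}$$

On $\partial R$ put $g=(z_1+z_2)/2$. Choose $\delta>0$ with
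$$z_1+4\delta\le g\le z_2-4\delta,\qquad\max(\pm g)>3\delta.$$
Set $K_\pm=\{\pm g\ge3\delta\}$, $\Gamma_\pm=\{\pm g>2\delta\}$ and $\Gamma=\Gamma_+\cup\Gamma_-$. Choose finite unions $\Gamma'_\pm$ of open geodesic balls with $\overline\Gamma_\pm\subset\Gamma_\pm'\subset\{\pm g>\delta\}$.

Near $\partial R$ write $x=y+t\nu(y)$, where $y\in\partial R$ and $\nu$ is the outer normal. Let $F_+\subset C(D')$ consist of the thin collar $\{y\in\Gamma'_+,\ 0<t<t_0\}$, together with thin tubes joining the outer side of each of its components to $\Omega$ through the top face. Define $F_-$ likewise, using $\Gamma'_-$ and the bottom face. The exterior of $R$ is connected and $N\ge3$, so the tubes can follow disjoint arcs. We can therefore arrange that $\overline F_+\cap\overline F_-=\emptyset$, that the tubes stay away from $\overline R$ and from the opposite face, and that
$$\Omega_F=\Omega\cup F_+\cup F_-$$
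is a domain. Let $G=\Omega_F\cap\operatorname{int}C(D')$.

By Lemma 3, choose $V>0$ so that, for $E_*=(\Omega_F,V1_G\,dx)$, all $w\in\mathcal W(E_*,U)$ have the same modulus on $G$.

By (4.1), the restriction of $w^-$ to $F_+\cup(\Omega\cap B_\rho(x_+))$ is an admissible test function. That set has first eigenvalue larger than $\Lambda$, so the restriction vanishes. By (R3), $w>0$ in $F_+$. Likewise $w<0$ in $F_-$.

Hence all these eigenfunctions agree on $G$ with one function $w_*$. Put $\lambda_*=m(E_*,U)$. By (R2) and (R3), the boundary slope $\ell=|\nabla w_*|$ is continuous and positive on $\Gamma'_+\cup\Gamma'_-$.

**Step 3. Coupling the room.** For $s\in\mathbb R$ let $g_s=e^{\max(\pm s,0)}|g|$ on $\overline\Gamma_\pm$. On the domain $\Omega_R=\Omega_F\cup R\cup\Gamma$ consider the $D'$-modification $E_{\varepsilon,s}$ with measure
$$V1_G\,dx+(\lambda_*-q)1_R\,dx+\Big(\frac{\ell}{\varepsilon g_s}\Big)^{p-1}1_\Gamma\,d\sigma.$$
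The wall coefficient is chosen so that a flux $\ell^{p-1}$ produces the boundary value $\varepsilon g_s$.

Fix $S>0$. Until the end of Step 4, limits are taken as $\varepsilon\to0$, uniformly for $|s|\le S$ and $w\in\mathcal W(E_{\varepsilon,s},U)$.

The energies $E_{\varepsilon,s}$ converge to the energy $E_0$ on the disjoint union $\Omega_F\cup R$ with the same volume potential. Indeed, they agree with $E_0$ where $E_0$ is finite. A limit of functions of bounded energy has zero trace on $\partial R$, so it lies in $W_0^{1,p}(\Omega_R\setminus\partial R)$.

Since $\lambda_1(R)>\Lambda$, members of $\mathcal W(E_0,U)$ vanish in $R$. They therefore belong to $\mathcal W(E_*,U)$. Consequently
$$\lambda:=m(E_{\varepsilon,s},U)\to\lambda_*,\qquad w\to w_0:=w_*1_G\ \text{ uniformly near }\overline\Gamma.\tag{4.3}$$
Here Lemma 1 gives $L^p$ convergence, and (R2) gives local uniform convergence off $\partial R$. On a small ball of radius $r$ centred on $\partial R$ near $\overline\Gamma$, (2.1) and (R4) give $\limsup\|w\|_\infty\le Cr$. Together these prove the uniform convergence.

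**Step 4. Boundary values in the room.** Put $W=w/\varepsilon$. We claim that, for small $\varepsilon$, the traces satisfy
$$0\le\pm W\le g_s+\delta\ \text{ on }\Gamma_\pm,\qquad\pm W\ge g_s-\delta\ \text{ on }K_\pm.\tag{4.4}$$
We treat the plus sign. For $y_0\in\Gamma_+$, consider on $\mathcal N=\{|y-y_0|<r,\ |t|<t_1\}$ the barriers
$$b_\pm=\ell(y_0)t^+\pm\big(\gamma|t|-At^2+|y-y_0|^2\big).$$
We choose $\gamma$ small, then $r\le\gamma$ small, then $A$ large, then $t_1\le\gamma/(4A)$ small. These choices are independent of $y_0$, $s$ and $\varepsilon$, and they achieve the following.

1. We have $\mathcal N\setminus\partial R\subset\Omega_R$, and $\mathcal N\subset\Omega_R$ if $y_0\in K_+$. Moreover $|w_0-\ell(y_0)t^+|\le\gamma|t|/4$ in $\mathcal N$. Hence $\pm(b_\pm-w_0)\ge\gamma|t|/2+|y-y_0|^2$. By (4.3), $b_-<w<b_+$ near $\partial\mathcal N$, with a margin independent of small $\varepsilon$.

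2. For $t\ne0$ we have $\gamma/2\le|\nabla b_\pm|\le C$ and $D^2b_\pm=\mp2A\,\nabla t\otimes\nabla t+O(1)$. Since $\Delta_pw$ is uniformly bounded off $\partial R$, large $A$ gives $-\Delta_pb_-\le-\Delta_pw\le-\Delta_pb_+$ there.

3. The jump $j_\pm$ of $\Phi(\nabla b_\pm)\cdot\nu$, from $t<0$ to $t>0$, equals $\ell(y_0)^{p-1}+o(1)$ as $\gamma\to0$.

For $0\le\varphi\in W_0^{1,p}(\Omega_R)$ supported in $\mathcal N$, property 2 and the equation for $w$ give
$$\pm\int\big(\Phi(\nabla w)-\Phi(\nabla b_\pm)\big)\cdot\nabla\varphi\le\pm\int_\Gamma\Big(j_\pm-(\ell/g_s)^{p-1}\Phi(W)\Big)\varphi\,d\sigma.\tag{4.5}$$

With the upper sign, take $\varphi=(w-b_+-\varepsilon c)^+1_{\mathcal N}$, where $c=g_s(y_0)+\delta$. It is admissible by property 1 and because $\varphi\le|w|$. At points of $\Gamma$ where $\varphi>0$ we have $W>c$. By property 3 and uniform continuity of $\ell/g_s$, the right side of (4.5) is nonpositive for small $\gamma$. Strict monotonicity of $\Phi$ gives $\varphi=0$.

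With the lower sign, take $\varphi=(b_-+\varepsilon c-w)^+1_{\mathcal N}$. If $y_0\in K_+$, this is admissible with $c=g_s(y_0)-\delta$. For any $y_0\in\Gamma_+$ it is admissible with $c=0$, because $b_-\le0$ on $\partial R$. In both cases $W<c$ at points of $\Gamma$ where $\varphi>0$, and again $\varphi=0$.

Taking traces gives the bounds (4.4) at a.e. nearby $y$, with $g_s(y_0)$ in place of $g_s(y)$ and an error $|y-y_0|^2/\varepsilon$. Letting $y_0\to y$ through countable dense subsets of $\Gamma_+$ and $K_+$ proves (4.4).

Since $W=0$ on $\partial R\setminus\Gamma$, (4.4) gives $W\ge g-3\delta$ on $\partial R$ for $s\ge0$, and $W\le g+3\delta$ for $s\le0$. Put $M_0=2\max_i\|z_i\|_\infty$. Using (2.1) and (4.2), we obtain
$$\begin{aligned}s\ge0:&\quad W\ge z_1+\delta\text{ on }\partial R,\quad W\ge-M_0\text{ in }R;\\ s\le0:&\quad W\le z_2-\delta\text{ on }\partial R,\quad W\le M_0\text{ in }R.\end{aligned}\tag{4.6}$$
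In the same way $|W|\le C(S)$ in $R$. Hence, uniformly in $R$,
$$-\Delta_pW=(q+\lambda-\lambda_*)\Phi(W)=q\Phi(W)+o(1).\tag{4.7}$$

**Step 5. A gap.** Define
$$\psi_1(W)=\int_R(z_1-W)^+,\qquad\psi_2(W)=\int_R(W-z_2)^+.$$
These cannot both vanish, because $z_1>z_2$ somewhere.

Let $\mathcal K_\eta$ be the class of bounded $W\in W^{1,p}(R)$ such that $W\ge-M_0$ in $R$, $W\ge z_1+\delta$ on $\partial R$, and $-\Delta_pW\ge q\Phi(W)-\eta$. We prove two facts about this class. Neither involves $\varepsilon$.

*(a) There is $\eta\in(0,1)$ such that $\psi_1$ takes no value in $(0,\eta)$ on $\mathcal K_\eta$.*

Suppose $W_j\in\mathcal K_{1/j}$ and $0<\psi_1(W_j)<1/j$. Solve
$$-\Delta_pZ_j=q\Phi(\min\{W_j,z_1\})-1/j,\qquad Z_j=z_1+\delta\ \text{ on }\partial R.$$
Then $W_j\ge Z_j$ by (R1). The right sides are bounded and tend to $q\Phi(z_1)$ in $L^1$. By (R2), $Z_j$ converges uniformly to the solution $Z$ with this right side, and $Z\ge z_1+\delta$ by (R1). So $W_j\ge z_1$ for large $j$, a contradiction.

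*(b) There is $S$ such that $\psi_1(W)=0$ whenever $W\in\mathcal K_\eta$ and $W\ge\delta e^S$ on $K_+$.*

Choose a smooth $\chi\not\equiv0$ on $\partial R$, supported in $K_+$, with $0\le\chi\le\delta$. Let $Y_S$ have boundary values $\chi$ and satisfy
$$-\Delta_pY_S=-(\beta M_0^{p-1}+1)e^{-(p-1)S}.$$
By (R1), $W\ge e^SY_S^+-M_0$. As $S\to\infty$, $Y_S$ converges to a $p$-harmonic function that is positive in $R$. By dominated convergence, $\psi_1(W)<\eta$ for large $S$, uniformly in $W$. Now apply (a).

Choose $\eta$ and then $S$ so that (a), (b) and their mirror images for $\psi_2$ hold. Then fix $\varepsilon$ so small that (4.4) holds and the error in (4.7) is at most $\eta$. Write $E_s=E_{\varepsilon,s}$ from now on.

**Step 6. The new well.** At $s=0$ some minimizer has $\psi_1>0$ or $\psi_2>0$. Assume the first; in the second case use $[-S,0]$ instead of $[0,S]$.

The energies $E_s$ depend continuously on $s$. So $\psi_1(w/\varepsilon)$ is a continuous function on the compact set
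$$\{(s,u):0\le s\le S,\ u\in M(E_s,U)\}.$$
By (4.6), (4.7) and (a), it takes no value in $(0,\eta)$. By (4.4) and (b), it vanishes when $s=S$. Hence there is a largest $s_*$ for which some minimizer has $\psi_1\ge\eta$, and $s_*<S$.

These minimizers form an open and closed part of $M(E_{s_*},U)$. Let $U'$ be a small neighbourhood of this part, whose closure lies in $U$ and misses the other minimizers. By Lemma 1, $U'$ is a well for $E_s$ when $s$ is near $s_*$, and
$$0\le m(E_s,U')-m(E_s,U)\to0\qquad(s\to s_*).$$
Suppose the difference were zero along a sequence $s_j\downarrow s_*$. The minimizers in $U'$ would then be minimizers in $U$, so they would have $\psi_1=0$. A subsequence would converge to a point of $M(E_{s_*},U')$ with $\psi_1=0$, which is impossible.

The difference therefore lies in $(0,\vartheta)$ for some $s$. Apply Lemma 4 to this $E_s$, with holes in $\Omega_R\cap\operatorname{int}C(D')$. Removing finitely many disjoint closed balls preserves connectedness. By Lemma 1, a sufficiently fine perforation is the required $\Omega'$. ∎

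## 5. Proof of the Theorem

**The first domain.** By Lemma 3, choose a small positive $V\in C(\overline\Omega_0)$ such that all members of $\mathcal W((\Omega_0,V\,dx),\Sigma)$ have the same modulus. Let $w$ be one of them.

Since $w$ changes sign, some ball in $\{w>0\}$ touches $\{w=0\}$ at a point of $\Omega_0$. By (R3), $\nabla w\ne0$ there. In suitable coordinates near this point, $\partial_Nw>0$ and $\{w=0\}$ is a $C^{1,\alpha}$ graph $x_N=f(x')$. Every other member of $\mathcal W$ is $C^1$ and has modulus $|w|$, so it equals $w$ or $-w$ in this neighbourhood.

Take small balls $D\Subset D_0$ centred at the projection of this point. Let $Z$ be the graph of $f$ over $\overline D_0$. As $h\downarrow0$, the domains $\Omega_0\setminus\overline{C(D_0)}$ increase to $\Omega_0\setminus Z$, so the corresponding energies with potential $V$ converge. Removing $Z$ does not change the global minimizers or their eigenfunctions, since they all vanish on $Z$. The estimates (R2) hold up to the faces over $\overline D$, uniformly in $h$. We may therefore fix a small $h$ such that:

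$(*)$ for each eigenfunction associated with a global minimizer, $\partial_Nw$ has one strict sign on the union of the two faces over $\overline D$.

Now replace $V$ by zero in a very thin neighbourhood of $\overline{C(D_0)}$. Then use Lemma 4 to replace the remaining potential by holes outside that neighbourhood. By Lemma 1 and (R2), both operations preserve $(*)$.

We obtain a domain $\Omega_1$ for which $D$ is free. Taking all the perturbations small, we have
$$|\Omega_0\setminus\Omega_1|<\epsilon,\qquad\lambda_2(\Omega_1)<\lambda_2(\Omega_0)+\epsilon.$$
By $(*)$, $M(\Omega_1,\Sigma)$ is the disjoint union of compact sets $M_+$ and $-M_+$, where $M_+$ corresponds to the positive sign. A small neighbourhood $U_1$ of $M_+$ is a well oriented over $D$.

By Lemmas 1 and 6, choose a ball $D_1\subset D$ so small that, for every $D_1$-modification $E$, the set $U_1$ is a well and $M(E,\Sigma)\subset U_1\cup(-U_1)$. Since $J_E$ is even,
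$$m(E,U_1)=m(E,\Sigma).\tag{5.1}$$

**The induction.** Fix a sequence $i(n)\le n$ that takes every positive integer value infinitely often. We construct domains $\Omega_n$, balls $D_n$ and sets $U_n$ with the following properties.

1. $D_n$ is free for $\Omega_n$, and $U_1,\dots,U_n$ are wells for $\Omega_n$ oriented over $D_n$.
2. For every $D_n$-modification $E$ of $\Omega_n$, these sets are wells and
$$0<m(E,U_{k+1})-m(E,U_{i(k)})<1/k\qquad(1\le k<n).$$
3. $\Omega_n\subset\Omega_{n+1}$ and $\Omega_{n+1}\cup C(D_{n+1})\subset\Omega_n\cup C(D_n)$.

Suppose stage $n$ is complete. Choose a ball $D''\Subset D_n$ and a point of $D_n\setminus\overline{D''}$. Apply Proposition 7 to $U_{i(n)}$, with balls $D'$ shrinking to this point and with $\vartheta\to0$. For the resulting domains, $D''$ remains free.

By Lemma 6, the eigenfunctions of the old wells and of the new well $U'$ converge, along subsequences, to eigenfunctions of the old wells of $\Omega_n$. The convergence is $C^1$ up to the faces over $\overline{D''}$. So all these wells are eventually oriented over $D''$.

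Let $\Omega_{n+1}$ be one such domain with $\vartheta<1/n$, and let $U_{n+1}=U'$. By Lemmas 1 and 6, a sufficiently small ball $D_{n+1}\subset D''$ gives property 2. Properties 1 and 3 hold by construction.

**The limit.** Let $\Omega=\bigcup_n\Omega_n$. It is a domain with $\Omega_1\subset\Omega\subset\Omega_0$, so it satisfies the two inequalities in the Theorem. By property 3, it is a $D_n$-modification of $\Omega_n$ for every $n$.

Thus every $U_n$ is a well for $\Omega$, and $m_n=m(\Omega,U_n)$ is an eigenvalue by Lemma 2. By (5.1), $m_1=\lambda_2(\Omega)\le m_n$ for all $n$. By property 2,
$$0<m_{k+1}-m_{i(k)}<1/k\qquad(k\ge1).$$
Each index occurs infinitely often as $i(k)$, so $\{m_n\}$ has no isolated point. Its closure is a perfect set with least element $\lambda_2(\Omega)$. It lies in $\operatorname{Spec}_p(\Omega)$, because the spectrum is closed. ∎

**Proof of the Corollary.** Take $\Omega$ as in the Theorem. Let $n_0$ be the number of its LS eigenvalues below $\lambda_2(\Omega)+\epsilon$, counted with multiplicity. Choose $n+n_0$ wells with distinct levels in $(\lambda_2(\Omega),\lambda_2(\Omega)+\epsilon)$.

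Exhaust $\Omega$ by an increasing sequence of smooth domains $\Omega^{(j)}$. Then $\Omega^{(j)}\to\Omega$. By Lemmas 1 and 2, for large $j$ these wells give $n+n_0$ distinct eigenvalues of $\Omega^{(j)}$ in $(\lambda_2(\Omega^{(j)}),\lambda_2(\Omega)+\epsilon)$. LS eigenvalues, including $\lambda_2$, do not decrease when the domain shrinks. So this interval has length at most $\epsilon$, and at most $n_0$ of these eigenvalues are LS eigenvalues. ∎
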